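# The homology of GL_n over function rings of curves, in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wendt described the homology of $GL_3$ over the function ring of an affine elliptic curve. We extend his results to all ranks and all curves. Over finite fields we determine the rational homology completely, by a product formula. This also counts the $\ell$-adic local systems of any rank with principal unipotent monodromy at one rational point, a case excluded by Deligne and Flicker. Over perfect fields we express Wendt's parabolic homology in terms of semisimple subalgebras, and in rank three we obtain a Hecke graph for every pointed curve.

## 1. Introduction

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over a field $k$, with function field $K$. Let $\infty$ be a closed point of degree $\delta$, and put $A=\mathcal O(X\setminus\infty)$. Let $P$ be a projective $A$-module of rank $n$. The groups $\Gamma=GL(P)$ and $\bar\Gamma=\Gamma/k^\times$ act on the Bruhat–Tits building $\mathcal B$ at $\infty$, which has dimension $n-1$.

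### 1.1. Previous results

- In rank two, Gekeler [Ge] computed $\dim H_1(\Gamma;\mathbb Q)$ for finite $k$. Knudson [Kn], using work of Takahashi, computed $H_*(PGL_2(A))$ for elliptic curves. Wendt [W1] treated the parabolic homology in rank two for general curves over algebraically closed fields.
- For $A=k[t]$, all ranks are covered by Soulé and Knudson; see [Kn].
- For $n=3$, $g=1$, $\delta=1$, Wendt [W2] described the parabolic homology, and hence $H_i(PGL_3(A))$ for $i\ge3$, by a "Hecke graph" of groups. He found that $GL_3(A)\backslash\mathcal B$ is homotopy equivalent to a wedge of $2$-spheres, $q^3$ of them if $k=\mathbb F_q$. In [W3] he computed the mod $\ell$ cohomology for $\ell\mid q-1$, $\ell\ge5$.
- For finite $k$, Harder [Ha] proved that $H_i(\Gamma;\mathbb Q)$ is finite-dimensional and vanishes for $i\ne0,n-1$. (His theorem concerns $SL(P)$, which has finite index in $\Gamma$.) He identified the top group with a space of cusp forms; see also [KY].
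- Deligne and Flicker [DF] counted the analogous cusp forms, or local systems, with Steinberg components at *two or more* places. Flicker [Fl] treated one place in rank two. Yu [Yu] treated the unramified case, generic ramification, and tame ramification in rank two.

To my knowledge, no formula for $\dim H_{n-1}(\Gamma;\mathbb Q)$ was known for $n=3$, $g\ge2$, or for $n\ge4$, $g\ge1$.

### 1.2. New results over finite fields

Let $k=\mathbb F_q$, and let $\alpha=(\alpha_1,\dots,\alpha_{2g})$ be the Frobenius eigenvalues of $X$. Then
$$h:=|\operatorname{Pic}A|=\delta\prod_j(1-\alpha_j),\qquad 
\zeta_A(-i)=\frac{(1-q^{\delta i})\prod_j(1-\alpha_jq^i)}{(1-q^i)(1-q^{i+1})}.$$
For fixed $\delta$, define
$$F(q,\alpha;T)=1+\frac h{1-q}\sum_{m\ge1}T^m\prod_{i=1}^{m-1}\zeta_A(-i).$$
Let $M_d$ be the number of monic irreducible polynomials of degree $d$ in $k[x]$, other than $x$.

**Theorem A.** For $n\ge2$, the number $b_n=\dim H_{n-1}(GL(P);\mathbb Q)$ depends only on $A$ and $n$. With $b_1:=0$,
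$$1+h\sum_{n\ge1}\bigl(1+(-1)^{n-1}b_n\bigr)T^n=\prod_{\gcd(d,\delta)=1}F(q^d,\alpha^d;T^d)^{-M_d}.\tag{1}$$

For example, put $h_d=\delta\prod_j(1-\alpha_j^d)$ if $\gcd(d,\delta)=1$, and $h_d=0$ otherwise. The coefficient of $T^3$ gives
$$1+b_3=\zeta_A(-1)\zeta_A(-2)+\frac{qh\,\zeta_A(-1)}{q-1}+\frac{q(q+1)h^2}{6(q-1)^2}+\frac{qh_2}{2(q+1)}+\frac{q(q+1)h_3}{3(q^2+q+1)h}.$$

**Theorem B.** Suppose $\delta=1$ and $n\ge2$.

1. There is a polynomial $\mathsf b_{g,n}$ with integer coefficients, depending only on $g$ and $n$, such that $b_n=\mathsf b_{g,n}(q,\alpha)$.
2. If $g=1$ and $a=q+1-|X(\mathbb F_q)|$, then $b_2=0$, $b_3=q^3$ and $b_4=q^6-aq^4$.
3. Let $\ell\nmid q$. Consider the isomorphism classes of irreducible rank $n$ $\overline{\mathbb Q}_\ell$-local systems on $(X\setminus\infty)_{\bar k}$ whose monodromy at $\infty$ is unipotent with one Jordan block. The number fixed by the $m$-th power of Frobenius is
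$$\mathsf b_{g,n}(q^m,\alpha^m)\prod_j(1-\alpha_j^m).$$

Part 2 recovers Wendt's number $q^3$ by an independent method. Part 3 shows that the count has the Lefschetz form $\sum n_i\gamma_i^m$ with $n_i\in\mathbb Z$, which [DF] proves for at least two places.

**Corollary C.** For $k$ finite and $n\ge3$, the space $Q_n=GL_n(A)\backslash\mathcal B$ is simply connected and is rationally a wedge of $b_n$ spheres $S^{n-1}$. For every curve, $Q_3$ is homotopy equivalent to a wedge of $b_3$ two-spheres. This integral statement fails in rank four: for the elliptic curve $y^2+xy=x^3+1$ over $\mathbb F_2$, the group $H_2(Q_4;\mathbb Z)$ has $11$-torsion.

### 1.3. New results over perfect fields

Let $k$ be perfect. In this subsection the coefficients are $\mathbb Z$ if $k$ is infinite, and $\mathbb Z[1/p]$ if $k$ is finite of characteristic $p$. We write $H^G_*$ for Borel equivariant homology.

For a simplex $\sigma$ of $\mathcal B$, let $R_\sigma\subset\operatorname{End}_A(P)$ be the algebra preserving its lattices. The *parabolic subcomplex* $\mathfrak P$ consists of the $\sigma$ with $R_\sigma\ne k$. For $k\neq\mathbb F_2$ this says that $\Gamma_\sigma$ is not central, as in [W2]. Let $\mathcal S$ be the poset of finite-dimensional semisimple $k$-subalgebras $R\ne k$ of $\operatorname{End}_A(P)$.

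If $\delta=1$, let $J$ be the Jacobian, so that $J(k)=\operatorname{Pic}A$. Let $\mathcal Z(P)$ be the set of effective zero-cycles $x=\sum m_zz$ on $J$ of degree $n$ and sum $\det P$. Put $G_x=\prod_zGL_{m_z}(k(z))$.

**Theorem D.** Let $n\ge2$.

1. For $G=\Gamma$ or $\bar\Gamma$, we have $H^G_*(\mathfrak P)\cong H^G_*(\mathcal S)$. The map $H_i^{\bar\Gamma}(\mathcal S)\to H_i(\bar\Gamma)$ is bijective for $i\ge n$, and injective with free cokernel for $i=n-1$.
2. If $\delta=1$ and $n=2$, then $H_i^{\bar\Gamma}(\mathfrak P)\cong\bigoplus_{x\in\mathcal Z(P)}H_i(G_x/k^\times)$.
3. If $\delta=1$ and $n=3$, there is a long exact sequence
$$\cdots\to\bigoplus_{(x,z)}H_i(G_{x-z})\to\bigoplus_{x\in\mathcal Z(P)}H_i(G_x/k^\times)\oplus\bigoplus_{z\in J(k)}H_i(GL(P'_z))\to H_i^{\bar\Gamma}(\mathfrak P)\to\cdots.$$
Here $P'_z$ has rank two and determinant $\det P-z$. The first sum is over $x\in\mathcal Z(P)$ and rational points $z$ in the support of $x$. The first map is the difference of the maps induced by the natural inclusions.

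Part 1 is a reduction to lower rank. For instance, if $k=\bar k$, then $R=\prod M_{m_j}(k)$ gives $P=\bigoplus P_j^{m_j}$ with $\operatorname{rk}P_j<n$. The stabilizer of $R$ is then a finite extension of $\prod_j(GL_{m_j}(k)\times GL(P_j))/k^\times$.

For $g=1$, the index sets in part 3 are $(\operatorname{Sym}^2X)(k)$, $\mathbb P^2(k)$ and $X(k)$. These are the edges and vertices of Wendt's Hecke graph.

We do not treat imperfect fields, and we do not compute the connecting map left open in [W2].

**Sources of the methods.** Theorem A combines an equivariant form of the Quillen–Grayson analysis of the unstable region [Gr] (compare [BC]) with a sum over centralizers in the style of Brown [Br]. Products over eigenvalues like (1) are familiar from the counting of bundles, for example in [Me]. Theorem D uses Quillen's poset methods [Qu] and the Nesterenko–Suslin lemma, which Knudson also used in this subject.

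## 2. Preliminaries

Let $\mathcal O$ be the local ring at $\infty$, with uniformizer $\pi$ and valuation $v$. Put $V=P\otimes_AK$. The vertices of $\mathcal B$ are the homothety classes of $\mathcal O$-lattices in $V$. Its points are the functions
$$\lambda(r)=\bigoplus_i\pi^{-\lfloor r+c_i\rfloor}\mathcal Oe_i\qquad(r\in\mathbb R),$$
up to translation in $r$. Here $(e_i)$ is a basis of $V$, and the $c_i\in\mathbb R$ are affine coordinates on its apartment. The lattices $\lambda(r)$ give the vertices of the smallest simplex containing $\lambda$.

A lattice $L$ glues with $P$ to a vector bundle $E_L$ on $X$. Since $A^\times=k^\times$, an element of $\Gamma$ stabilizing a simplex $\sigma$ fixes each of its lattices. Thus $\Gamma_\sigma=R_\sigma^\times$, and $R_\sigma\subset\operatorname{End}(E_L)$ is finite-dimensional. We use freely Steinitz's theorem that $P$ is determined by its rank and determinant.

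Let $\Delta(V)$ be the poset of proper nonzero subspaces of $V$. By the Solomon–Tits theorem, its reduced rational homology is concentrated in degree $n-2$, where it is the Steinberg module $\operatorname{St}(V)$. For $n=1$ we use $\tilde H_{-1}(\emptyset)=\mathbb Q$.

**Lemma 1.** Let $R$ be a finite-dimensional $k$-algebra.

(a) If $R\subset\operatorname{End}_A(P)$, the full subcomplex $\mathcal B^R$ on the $R$-stable lattices is contractible.

(b) Suppose $R$ acts linearly on a finite-dimensional vector space $V'$ over a division ring, and $\operatorname{rad}R$ acts nontrivially. Then the poset $\Delta(V')^R$ of $R$-stable proper nonzero subspaces is contractible.

*Proof.* (a) The subcomplex contains $RL$ for any lattice $L$. In an apartment it is defined by the inequalities $v(f_{ij})\ge c_j-c_i$ for $f\in R$. So it is nonempty and convex.

(b) Let $V_0$ be the subspace killed by $\operatorname{rad}R$. It is proper and $R$-stable. Since the radical is nilpotent, $V_0$ meets every nonzero stable $W$ nontrivially. The inclusions $W\supset W\cap V_0\subset V_0$ give a contraction. ∎

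## 3. The unstable region

In Sections 3–5, $k=\mathbb F_q$ and homology is rational unless stated otherwise.

For $W\in\Delta(V)$, let $E_L\cap W$ and $E_L/W$ be the corresponding subbundle and quotient bundle. Put
$$d_W(L)=\mu_{\min}(E_L\cap W)-\mu_{\max}(E_L/W),$$
where $\mu_{\min},\mu_{\max}$ are the extreme Harder–Narasimhan slopes. This depends only on the class of $L$. It is positive exactly when $E_L\cap W$ occurs in the Harder–Narasimhan filtration, and it is then the gap between the adjacent slopes. Both $\mu_{\min}$ and $\mu_{\max}$ are nondecreasing under inclusions of bundles of equal rank.

Fix $t\ge0$. Let $Y_W$ be the full subcomplex on the vertices with $d_W>t$, and put $Y=\bigcup_WY_W$. Any given simplex lies outside $Y$ when $t$ is large.

**Lemma 2.** (a) There are finitely many $\Gamma$-orbits of simplices not in $Y$.

(b) Let $\gamma\in\Gamma$ have finite order and centralizer $C(\gamma)$. Then $H_i(\mathcal B^\gamma,Y^\gamma)\cong\tilde H_{i-1}(\Delta(V)^\gamma)$ as $C(\gamma)$-modules.

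*Proof.* (a) If $L\subset L'\subset\pi^{-1}L$, then $d_W(L')\ge d_W(L)-\delta$. So at a vertex of a simplex outside $Y$, all slope gaps are at most $t+\delta$. Up to twisting by $\mathcal O_X(\infty)$ there are finitely many such bundles. Finally, $\mathcal B$ is locally finite.

(b) The Harder–Narasimhan filtration is unique. Hence $Y^\gamma$ is covered by the $Y_W\cap\mathcal B^\gamma$ with $W\in\Delta(V)^\gamma$, and several of these can meet only if the subspaces form a flag. We claim that for each $\gamma$-stable flag $\tau$, the complex
$$Y^\gamma_\tau=\mathcal B^\gamma\cap\bigcap_{W\in\tau}Y_W$$
is contractible. Granting this, the Mayer–Vietoris spectral sequence identifies $H_*(Y^\gamma)$ equivariantly with $H_*(\Delta(V)^\gamma)$. Since $\mathcal B^\gamma=\mathcal B^{k[\gamma]}$ is contractible, (b) follows.

For $W\in\tau$ and $s\ge0$, define
$$(\phi^W_s\lambda)(r)=\lambda(r)+\bigl(\lambda(r+s)\cap W\bigr).$$
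Every simplex lies in an apartment whose basis contains a basis of $W$. There $\phi_s^W$ adds $s$ to the $c_i$ with $e_i\in W$. So $\phi^W$ is a continuous deformation of the identity of $\mathcal B$, and it commutes with $\gamma$.

Put $L_0=\lambda(r)$, $L_1=\lambda(r+s)$ and $L'=(\phi_s^W\lambda)(r)$. Then
$$L_0\subset L'\subset L_1,\qquad L'\cap W=L_1\cap W,\qquad L'+W=L_0+W.$$
Monotonicity of slopes gives:

- $d_{W'}(L')\ge d_{W'}(L_1)$ if $W'\subset W$;
- $d_{W'}(L')\ge d_{W'}(L_0)$ if $W'\supset W$;
- $d_W(L')\ge d_W(L_0)+\delta\lfloor s\rfloor$.

Thus $\phi^W_s$ preserves $Y_{W'}$ for all $W'\in\tau$. For large $s$ it moves any given compact set into $Y_W$.

Applying these deformations successively for all $W\in\tau$ moves any compact subset of $\mathcal B^\gamma$ into $Y_\tau^\gamma$, while keeping $Y_\tau^\gamma$ inside itself. So $Y_\tau^\gamma$ is nonempty. Every sphere in it bounds a disc in $\mathcal B^\gamma$, and hence is null-homotopic in $Y_\tau^\gamma$. This proves the claim. ∎

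## 4. Proof of Theorem A

Let $\chi(P)=\sum_i(-1)^i\dim H_i(GL(P))$. By Harder's theorem, $\chi(P)=1+(-1)^{n-1}\dim H_{n-1}(GL(P))$ for $n\ge2$. Let
$$e(P)=\sum_{\sigma\in\Gamma\backslash(\mathcal B-Y)}(-1)^{\dim\sigma}.$$
We compute $e(P)$ in two ways. We work in $\mathbb Q[\operatorname{Pic}A][[T]]$ and write $[P]=[\det P]\,T^{\operatorname{rk}P}$, so that $[P\oplus P']=[P][P']$. Sums over modules are over isomorphism classes of nonzero finitely generated projective modules.

### Step 1. The sum over flags

Stabilizers of simplices are finite, so $e(P)$ is the Euler characteristic of $H^\Gamma_*(\mathcal B,Y)$. By Lemma 2(b) with $\gamma=1$,
$$e(P)=(-1)^{n-1}\sum_i(-1)^i\dim H_i(\Gamma;\operatorname{St}(V)).$$

In degree $r-2$, the augmented chain complex of $\Delta(V)$ has as basis the flags $0=V_0\subsetneq\dots\subsetneq V_r=V$. The modules $P_i=(P\cap V_i)/(P\cap V_{i-1})$ are projective, so the induced filtration of $P$ splits. Hence orbits of flags correspond to sequences of isomorphism classes $(P_1,\dots,P_r)$ with $\bigoplus P_i\cong P$.

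The stabilizer of a flag is an extension of $\prod GL(P_i)$ by a locally finite $p$-group, which is rationally acyclic. Shapiro's lemma gives
$$e(P)=\sum_{r\ge1}(-1)^{r-1}\sum_{P_1\oplus\dots\oplus P_r\cong P}\chi(P_1)\cdots\chi(P_r).$$
Equivalently,
$$1+\sum_P\chi(P)[P]=\Bigl(1-\sum_Pe(P)[P]\Bigr)^{-1}.\tag{2}$$

### Step 2. The sum over centralizers

By Lemma 2(a), there are finitely many orbits of pairs $(\sigma,\gamma)$ with $\sigma\notin Y$ and $\gamma\in\Gamma_\sigma$. Count each orbit with weight $(-1)^{\dim\sigma}$ divided by the order of its stabilizer. Summing first over $\gamma$, or first over $\sigma$, gives
$$e(P)=\sum_{[\gamma]}r(\gamma),\qquad r(\gamma)=\sum_{\sigma\in C(\gamma)\backslash(\mathcal B^\gamma-Y^\gamma)}\frac{(-1)^{\dim\sigma}}{|C(\gamma)_\sigma|}.\tag{3}$$
Here $[\gamma]$ runs over conjugacy classes of elements of finite order. Only finitely many terms occur in total.

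We evaluate $r(\gamma)$ using the Hattori–Stallings rank [Ba, St]. For a finitely generated projective $\mathbb QG$-module defined by an idempotent matrix, this rank is the trace of the matrix, viewed as a finitely supported function on the conjugacy classes of $G$. It extends by alternating sums to modules $N$ of type FP, that is, with a finite resolution by such projectives. Let $\rho_G(N)$ be its value at $1$. We need four standard properties.

- (R1) $\rho_G(\mathbb Q[G/H])=1/|H|$ for finite $H$.
- (R2) $\rho_{G\times G'}(N\otimes N')=\rho_G(N)\rho_{G'}(N')$.
- (R3) If a bounded complex $C_*$ of finitely generated projectives has homology $N$ concentrated in degree $j$, then $N$ is of type FP and $\sum(-1)^i\rho_G(C_i)=(-1)^j\rho_G(N)$.
- (R4) If a central element $z$ of infinite order acts trivially on $N$, then $\rho_G(N)=0$.

Property (R4) is Stallings's argument. Multiplication by $z$ on a resolution is homotopic to the identity, so the rank is invariant under translation by $z$. Its support is finite, so it vanishes at $1$.

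By (R1), $r(\gamma)$ is the alternating sum of $\rho_{C(\gamma)}$ over the chain complex of $(\mathcal B^\gamma,Y^\gamma)$.

### Step 3. The identity element

Put $w_n(A)=\frac1{q-1}\prod_{i=1}^{n-1}\zeta_A(-i)$.

**Lemma 3.** The module $\operatorname{St}(V)$ is of type FP over $\mathbb Q\Gamma$, and $\rho_\Gamma(\operatorname{St}(V))=(-1)^{n-1}w_n(A)$.

*Proof.* By Lemma 2 and (R3), the module is of type FP and $r(1)=(-1)^{n-1}\rho_\Gamma(\operatorname{St}(V))$ for every $t$. We will let $t\to\infty$.

Siegel's formula [DR] says that, for rank $n$ bundles with a given determinant,
$$\sum_E\frac1{|\operatorname{Aut}E|}=\frac{q^{(n^2-1)(g-1)}}{q-1}\prod_{i=2}^n\zeta_X(i)=\frac1{q-1}\prod_{i=1}^{n-1}\zeta_X(-i)=:\beta.$$
The second equality is the functional equation. Choose a line bundle $\mathcal L$ on $X$ extending $\det P$. The orbits of vertices correspond to the bundles with determinant $\mathcal L(j\infty)$, $0\le j<n$. So the sum of $1/|\Gamma_y|$ over the orbits of vertices $y$ is $n\beta$.

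It follows that the sum over all orbits of simplices converges absolutely. Letting $t\to\infty$ gives
$$r(1)=\sum_{\sigma\in\Gamma\backslash\mathcal B}\frac{(-1)^{\dim\sigma}}{|\Gamma_\sigma|}=n\beta\sum_{\sigma\ni y}\frac{(-1)^{\dim\sigma}}{\dim\sigma+1},$$
where $y$ is any vertex.

Write $(u;q)_m=\prod_{i=0}^{m-1}(1-uq^i)$ and $Q=q^\delta$. The simplices containing $y$ correspond to flags in $\mathbb F_Q^n$. So the last sum equals
$$\sum_{r\ge1}\frac{(-1)^{r-1}}r\sum_{\substack{n_1+\dots+n_r=n\\n_i\ge1}}\frac{(Q;Q)_n}{\prod_i(Q;Q)_{n_i}}=\frac{(Q;Q)_n}{n(1-Q^n)}.$$
Here we used Euler's identity $\log\sum_{m\ge0}u^m/(Q;Q)_m=\sum_{m\ge1}u^m/(m(1-Q^m))$. Hence $r(1)=\beta\prod_{i=1}^{n-1}(1-Q^i)=w_n(A)$. ∎

### Step 4. The other elements

If $\gamma$ is not semisimple, then $k[\gamma]$ has nonzero radical. Lemmas 1(b) and 2(b) show that $(\mathcal B^\gamma,Y^\gamma)$ is acyclic, so $r(\gamma)=0$.

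Let $\gamma$ be semisimple of finite order. Then $k[\gamma]$ is a product of fields $k[x]/(f)$, with $f\ne x$ monic and irreducible. Accordingly $P=\bigoplus_fP_f$, where $P_f$ is projective of some rank $m_f\geq 1$ over the Dedekind domain $A_f=A[x]/(f)$. Conjugacy classes of such $\gamma$ correspond to isomorphism classes of finite families $(P_f)$ with $\bigoplus P_f\cong P$ over $A$. Also $C(\gamma)=\prod_fGL_{A_f}(P_f)$.

The lattice of $\gamma$-stable subspaces of $V$ is the product of the subspace lattices of the $K[x]/(f)$-vector spaces $V_f=P_f\otimes_AK$. The proper part of a product of two bounded posets is canonically homeomorphic to the suspension of the join of their proper parts [Wa]. So $H_*(\mathcal B^\gamma,Y^\gamma)$ is $\bigotimes_f\operatorname{St}(V_f)$, concentrated in degree $\sum m_f-1$. There are two cases.

*Some $\deg f$ is not prime to $\delta$.* Then $A_f$ has several places at infinity, so it has a unit of infinite order. This gives a central element of $C(\gamma)$ acting trivially on $\Delta(V)^\gamma$. By (R3) and (R4), $r(\gamma)=0$.

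*Every $\deg f$ is prime to $\delta$.* Then each $A_f$ is a ring of the same kind as $A$, over the field $k[x]/(f)$ and with the same $\delta$. Lemma 3, (R2) and (R3) give
$$-r(\gamma)=\prod_f\bigl(-w_{m_f}(A_f)\bigr).$$

Substituting in (3), we obtain
$$1-\sum_Pe(P)[P]=\prod_{f:\ \gcd(\deg f,\delta)=1}\Bigl(1-\sum_{P_f}w_{\operatorname{rk}_{A_f}P_f}(A_f)\,[P_f]\Bigr),\tag{4}$$
where $[P_f]$ is the class of the underlying $A$-module.

### Step 5. Conclusion

Let $d=\deg f$ be prime to $\delta$. Since $A_f$ is free over $A$, the class $\det_AP_f$ is the norm of $\det_{A_f}P_f$.

The norm $\operatorname{Pic}A_f\to\operatorname{Pic}A$ is surjective. Indeed, the degree gives an exact sequence
$$0\to\operatorname{Pic}^0X\to\operatorname{Pic}A\to\mathbb Z/\delta\to0,$$
and likewise for $A_f$. On $\operatorname{Pic}^0$ the norm is onto by Lang's theorem. On $\mathbb Z/\delta$ it is multiplication by $d$.

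Let $\varepsilon=\frac1h\sum_{c\in\operatorname{Pic}A}[c]$, an idempotent. By surjectivity of the norm, the factor for $f$ in (4) is
$$1-\varepsilon\,|\operatorname{Pic}A_f|\sum_{m\ge1}w_m(A_f)T^{dm}=(1-\varepsilon)+\varepsilon F(q^d,\alpha^d;T^d).$$
Let $\Pi$ be the right side of (1). Then (2) gives
$$1+\sum_P\chi(P)[P]=(1-\varepsilon)+\varepsilon\Pi.$$
So for every $P$ of rank $n$, the number $h\chi(P)$ is the coefficient of $T^n$ in $\Pi$. This proves Theorem A. ∎

## 5. Consequences

### Proof of Theorem B(1)

For $\delta=1$, the series $F$ is basic hypergeometric:
$$F=\sum_{m\ge0}\frac{\prod_j(\alpha_j;q)_m}{(q;q)_m}T^m.$$
Treat $q$ and the $\alpha_j$ as indeterminates. Define $\Omega=\sum_{n\ge1}\Omega_nT^n$ by
$$\log F=\sum_{e\ge1}\frac{\Omega(q^e,\alpha^e;T^e)}{e(1-q^e)}.\tag{5}$$
By Möbius inversion, each $\Omega_n$ is a polynomial in $\alpha$ whose coefficients are rational functions of $q$, regular at $q=0$.

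We use a theorem of Kontsevich and Soibelman [KS, §6.1, Theorem 9]. Call a power series in variables $x=(x_0,\dots,x_s)$ *admissible* if it has the form
$$\prod_{\nu\ne0}\prod_{i\in\mathbb Z}(q^{i/2}x^\nu;q)_\infty^{c(i,\nu)},$$
with integers $c(i,\nu)$, only finitely many of which are nonzero for each $\nu$. The theorem says that, for a symmetric integer matrix $S$, multiplying the coefficient of each $x^\nu$ by $(-q^{1/2})^{\nu^{t}S\nu}$ preserves admissibility.

Euler's identity gives $(u;q)_m=(u;q)_\infty\sum_{l\ge0}q^{ml}u^l/(q;q)_l$. Therefore
$$F=\prod_j(\alpha_j;q)_\infty\sum_{m,l_1,\dots,l_{2g}\ge0}q^{m\sum_jl_j}\frac{T^m}{(q;q)_m}\prod_j\frac{\alpha_j^{l_j}}{(q;q)_{l_j}}.$$
The sum is such a twist of the admissible series $(T;q)_\infty^{-1}\prod_j(\alpha_j;q)_\infty^{-1}$. So $F$ is admissible in the variables $(T,\alpha)$. This means that the coefficients of $\Omega_n$ lie in $\mathbb Z[q^{\pm1/2}]$. Being rational in $q$ and regular at $0$, they lie in $\mathbb Z[q]$.

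Since $\sum_{d\mid r}dM_d=q^r-1$, equation (5) shows that the right side of (1) is the specialization of
$$\exp\sum_{r\ge1}\frac{\Omega(q^r,\alpha^r;T^r)}r.\tag{6}$$
Write $\Omega=\sum c_uu$, where $u$ runs over monomials and $c_u\in\mathbb Z$. Then (6) is $\prod_u(1-u)^{-c_u}$, which lies in $\mathbb Z[q,\alpha][[T]]$.

Setting any $\alpha_j=1$ gives $F=1$ and $\Omega=0$. So every coefficient of a positive power of $T$ in (6) is divisible by $\prod_j(1-\alpha_j)$. Dividing by this product in (1) gives $\mathsf b_{g,n}$. ∎

### Proof of Theorem B(2)

Here $\alpha_1+\alpha_2=a$, $\alpha_1\alpha_2=q$ and $h=q+1-a$. Comparing coefficients gives
$$F(T)-F(qT)=T\bigl(F(T)-aF(qT)+qF(q^2T)\bigr).$$
Thus $\Theta(T)=F(qT)/F(T)$ satisfies $\Theta(T)=1-T\bigl(1-a\Theta(T)+q\Theta(T)\Theta(qT)\bigr)$. With $u_j=q+q^j-a$, this yields
$$\Theta=1-hT+hu_2T^2-h(u_2u_3+q^2h)T^3+h\bigl(u_2u_3u_4+q^2hu_4+q^2(1+q)hu_2\bigr)T^4+\cdots.$$
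By (5), $-\log\Theta=\sum_{n,e}\frac{1-q^{ne}}{e(1-q^e)}\Omega_n(q^e,\alpha^e)T^{ne}$. Solving successively,
$$\Omega_1=h,\qquad\Omega_2=-qh,\qquad\Omega_3=h(q^3-qa),$$
$$\Omega_4=-h\bigl(q^6+q^4+q^3-q^2-a(q^4+q^3+q^2)+qa^2\bigr).$$
Modulo $T^5$, the series (6) is therefore
$$\Bigl(1+h\sum_{m\ge1}\tfrac{q^m-1}{q-1}T^m\Bigr)\bigl(1-qhT^2-q^2ahT^4\bigr)\bigl(1+\Omega_3T^3+\Omega_4T^4\bigr).$$
This equals $1+h\bigl(T+T^2+(1+q^3)T^3+(1-q^6+aq^4)T^4\bigr)$. ∎

### Proof of Theorem B(3)

By base change we may take $m=1$. Let $\mathcal C$ be the set of cuspidal automorphic representations of $GL_n$ over $K$ that are Steinberg at $\infty$ and unramified elsewhere.

Kondo and Yasuda [KY, Theorem 2(1)], following Harder, identify the limit over all levels of the top homology of the adelic quotients of $\mathcal B$. It is the direct sum of the finite parts of the cuspidal representations that are Steinberg at $\infty$. Taking $GL_n(\hat A)$-invariants gives
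$$|\mathcal C|=\sum_{\operatorname{rk}P=n}\dim H_{n-1}(GL(P))=hb_n.$$

Now allow any unramified twist of the Steinberg representation at $\infty$. Since $\delta=1$, each orbit of these cuspidal representations under twisting by the characters $z^{\deg}$ contains exactly one element of $\mathcal C$.

By Lafforgue's correspondence [La], including its local compatibility (see [DF, §1]), these representations correspond to the irreducible rank $n$ lisse Weil sheaves on $X\setminus\infty$ with principal unipotent monodromy. The correspondence respects twisting.

Such a sheaf is geometrically semisimple. Having one Jordan block, it is geometrically irreducible. Conversely, a Frobenius-fixed irreducible local system extends to a Weil sheaf, uniquely up to twist by Schur's lemma. So the required number is $hb_n$. ∎

### Proof of Corollary C

For $n\ge3$, the group $SL_n(A)$ is generated by elementary matrices [BMS]. So $GL_n(A)$ is generated by elements of finite order, and these have fixed points in $\mathcal B$. By Armstrong [Ar], $\pi_1(Q_n)$ is the quotient of $GL_n(A)$ by the subgroup generated by the elements with fixed points. Hence it is trivial.

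Also $H_*(Q_n;\mathbb Q)=H_*(GL_n(A);\mathbb Q)$. The two assertions about wedges of spheres now follow from the Hurewicz and Whitehead theorems. For $n=3$ we use that $H_2$ of a $2$-complex is free.

The curve in the example has $q=2$ and $a=-1$, and $GL_n(A)=SL_n(A)$. By homological stability for Dedekind domains [vdK], $H_2(GL_4(A);\mathbb Z)$ surjects onto $H_2(GL_\infty(A);\mathbb Z)=K_2(A)$.

By the localization sequence, the image of $K_2(A)$ in $K_2(K)$ contains the kernel of all tame symbols. By Tate [Ta], this kernel has order $\prod_j(1-q\alpha_j)=1-aq+q^3=11$.

The group $GL_4(A)$ has no element of order $11$, because $2$ has order $10$ modulo $11$. Thus $H_2(Q_4;\mathbb Z_{(11)})=H_2(GL_4(A);\mathbb Z_{(11)})\ne0$, whereas $H_2(Q_4;\mathbb Q)=0$. ∎

## 6. Proof of Theorem D

Now $k$ is perfect, and coefficients are as in §1.3.

Let $\mathfrak A$ be either $\operatorname{End}_A(P)$ or a finite-dimensional semisimple $k$-algebra. Let $\mathcal F(\mathfrak A)$ be the poset of finite-dimensional subalgebras different from $k$ and $\mathfrak A$. Let $\mathcal S(\mathfrak A)$ be the subposet of semisimple ones.

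**Proposition 4.** For $G=\mathfrak A^\times/k^\times$, we have $H^G_*(\mathcal F(\mathfrak A),\mathcal S(\mathfrak A))=0$.

*Proof.* We induct on $\dim\mathfrak A$, treating $\operatorname{End}_A(P)$ last. Write $\mathcal F,\mathcal S$ for the two posets.

If $\mathfrak A=\operatorname{End}_A(P)$, put $\Delta=\Delta(V)$. If $\mathfrak A=\prod\operatorname{End}_{D_i}(V_i)$ with division algebras $D_i$, let $\Delta$ be the join of the $\Delta(V_i)$. For a simplex $\tau$ of $\Delta$, let $\mathfrak p_\tau\subsetneq\mathfrak A$ be the algebra preserving it. Let $\Delta^R$ consist of the $\tau$ with $R\subset\mathfrak p_\tau$. By Lemma 1(b), $\Delta^R$ is contractible if $R\in\mathcal F$ is not semisimple.

For $\mathcal D=\mathcal F$ or $\mathcal S$, let $I(\mathcal D)\subset|\mathcal D|\times\Delta$ be the union of the cells $c\times\tau$, where $c$ is a chain in $\mathcal D$ with $\max c\subset\mathfrak p_\tau$. The proposition follows from two claims.

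**Claim 1.** $H_*^G(I(\mathcal F),I(\mathcal S))=0$.

Filter by the skeleta of $\Delta$. It suffices to prove $H_*^{G_\tau}(\mathcal F_\tau,\mathcal S_\tau)=0$ for each $\tau$, where $\mathcal F_\tau$ and $\mathcal S_\tau$ consist of the members contained in $\mathfrak p_\tau$.

Splitting the flags gives orthogonal idempotents $e_1,\dots,e_r$ with sum $1$ and $r\ge2$, such that
$$\mathfrak p_\tau=\mathfrak m\oplus\mathfrak n,\qquad\mathfrak m=\bigoplus_ie_i\mathfrak Ae_i,\qquad\mathfrak n=\bigoplus_{i<j}e_i\mathfrak Ae_j.$$
Put $Z=\bigoplus ke_i$ and $M=\mathfrak m^\times/k^\times$. Then $G_\tau=M\ltimes(1+\mathfrak n)$. We need the following fact.

$(*)$ *Let $M'\subset M$ be a subgroup containing $Z^\times/k^\times$. Let $\mathfrak n'\subset\mathfrak n$ be an $M'$-stable $Z$-sub-bimodule closed under products. Then $M'\ltimes(1+\mathfrak n')\to M'$ is a homology isomorphism.*

For finite $k$ this holds because $1+\mathfrak n'$ is a locally finite $p$-group. For infinite $k$, put $N_j=M'\ltimes(1+\mathfrak n'(e_1+\dots+e_j))$. Then $N_1=M'$ and $N_j=N_{j-1}\ltimes U_j$, where $U_j=1+\mathfrak n'e_j$ is a $k$-vector space. The elements $1+(c^{-1}-1)e_j$, for $c\in k^\times$, are central in $N_{j-1}$ and act on $U_j$ as the scalars $c$.

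The Nesterenko–Suslin lemma [NS, §1] states that $H_*(k^\times;H_s(U;\mathbb F))=0$ for $s>0$, for any vector space $U$ over an infinite field $k$ and any prime field $\mathbb F$. Two applications of the Hochschild–Serre spectral sequence show that $N_j\to N_{j-1}$ is a homology isomorphism over every prime field, and hence over $\mathbb Z$. This proves $(*)$.

The poset $\mathcal F_\tau$ is contractible. To see this, map it by reduction modulo $\mathfrak n$ to the poset of all finite-dimensional subalgebras of $\mathfrak m$, which has least element $k$. For such a subalgebra $R'$, every finitely generated subalgebra of $R'\oplus\mathfrak n$ is finite-dimensional, because $\mathfrak n$ is nilpotent. So the fibre $\{R\in\mathcal F_\tau:R\subset R'\oplus\mathfrak n\}$ is nonempty and directed. Quillen's fibre lemma [Qu, Proposition 1.6] applies.

Let $\mathcal S_{\mathfrak m}$ consist of the members of $\mathcal S$ contained in $\mathfrak m$. It is contractible by $R\subset RZ\supset Z$, since $RZ=\prod Re_i$ is semisimple.

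Reduction modulo $\mathfrak n$ is injective on each semisimple subalgebra, so it defines a retraction $\mathcal S_\tau\to\mathcal S_{\mathfrak m}$ that preserves lengths of chains. Since $k$ is perfect, the Wedderburn–Malcev theorem shows that two semisimple algebras with the same reduction are conjugate under $1+\mathfrak n$. (Apply it in the finite-dimensional algebra they generate.) A lift of a chain is determined by the lift of its largest member. So $G_\tau$-orbits of chains in $\mathcal S_\tau$ correspond bijectively to $M$-orbits of chains in $\mathcal S_{\mathfrak m}$.

The $G_\tau$-stabilizer of a chain $c$ in $\mathcal S_{\mathfrak m}$ is $M_c\ltimes(1+\mathfrak n')$, where $\mathfrak n'$ is the centralizer of $\max c$ in $\mathfrak n$. By $(*)$, the natural maps
$$H_*^{G_\tau}(\mathcal S_\tau)\to H_*^M(\mathcal S_{\mathfrak m})\to H_*(M)\leftarrow H_*(G_\tau)\leftarrow H_*^{G_\tau}(\mathcal F_\tau)$$
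are all isomorphisms. This proves Claim 1.

**Claim 2.** The projection $H_*^G(I(\mathcal F),I(\mathcal S))\to H_*^G(\mathcal F,\mathcal S)$ is an isomorphism.

Filter both relative chain complexes by the dimension of the algebra $\max c$. For $R\in\mathcal F$, let $C_R$ be the part of the associated graded complex spanned by the chains with largest member $R$ that do not lie entirely in $\mathcal S$. It suffices to show that
$$H_*(G_R;C_R\otimes C_*(\Delta^R))\to H_*(G_R;C_R)$$
is an isomorphism for each $R$.

If $R$ is not semisimple, this holds because $\Delta^R$ is contractible.

If $R$ is semisimple, then $C_R$ is a shift of $C_*(\mathcal F(R),\mathcal S(R))$. By induction $H_*(R^\times/k^\times;C_R)=0$. The group $R^\times/k^\times$ is normal in $G_R$ and acts trivially on $\Delta^R$. So both sides vanish, by Hochschild–Serre. ∎

### Proof of Theorem D(1)

Take $\mathfrak A=\operatorname{End}_A(P)$. Consider the union of the cells $c\times\sigma\subset|\mathcal F|\times\mathfrak P$ with $\max c\subset R_\sigma$. Its fibre over $c$ is $\mathcal B^{\max c}$, which is contractible by Lemma 1(a). Its fibre over $\sigma$ is a poset with greatest element $R_\sigma$. Hence $\mathfrak P$ and $\mathcal F$ have the same equivariant homology.

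Proposition 4 now gives $H^{\bar\Gamma}_*(\mathfrak P)\cong H_*^{\bar\Gamma}(\mathcal S)$. The statement for $\Gamma$ follows from universal coefficients and the spectral sequence of the central extension $\Gamma\to\bar\Gamma$.

The group $\bar\Gamma$ acts freely on the simplices outside $\mathfrak P$. So
$$H_i^{\bar\Gamma}(\mathcal B,\mathfrak P)=H_i(\Gamma\backslash\mathcal B,\Gamma\backslash\mathfrak P).$$
This vanishes for $i\ge n$ and is free for $i=n-1$. The long exact sequence of the pair gives the remaining assertions. ∎

### Proof of Theorem D(2) and (3)

Let $\delta=1$. Then $A_{\bar k}^\times=\bar k^\times$, and $\operatorname{Pic}(A\otimes k')=J(k')$ for every algebraic extension $k'/k$.

Call $R\in\mathcal S$ *full* if $R_{\bar k}$ contains $n$ nonzero orthogonal idempotents $e_i$. These split $P_{\bar k}$ into invertible modules $L_i$. Let $I_{ij}\subset\operatorname{Hom}(L_j,L_i)$ consist of zero and the isomorphisms. It is a $\bar k$-space of dimension at most one, and $\bigoplus I_{ij}$ is a semisimple algebra.

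In any finite-dimensional semisimple algebra $R'\supset R_{\bar k}$, the $e_i$ are primitive. So every nonzero element of $e_iR'e_j$ is an isomorphism $L_j\to L_i$. Hence $\bigoplus I_{ij}$ is the largest such $R'$. It is therefore Galois-stable, and it descends to the largest member $\hat R$ of $\mathcal S$ containing $R$. The cycle $x=\sum[L_i]$ depends only on $\hat R$, and so lies in $\mathcal Z(P)$.

Conversely, let $x=\sum m_zz\in\mathcal Z(P)$, and let $L_z$ be the invertible $A\otimes k(z)$-module given by $z$. By Steinitz's theorem, $\bigoplus L_z^{m_z}\cong P$. This realizes $R_x=\prod M_{m_z}(k(z))$ as a maximal full algebra with cycle $x$.

Over $\bar k$, an automorphism of the module that normalizes $(R_x)_{\bar k}$ cannot permute its simple factors, because their invertible modules are non-isomorphic. By Skolem–Noether and $A_{\bar k}^\times=\bar k^\times$, the normalizer is thus $(R_x)_{\bar k}^\times$. Two maximal full algebras with the same cycle are conjugate over $\bar k$. They are then conjugate over $k$, by Hilbert's Theorem 90 for $R_x^\times$. So the orbits of maximal full algebras are indexed by $\mathcal Z(P)$, and the stabilizer of $R_x$ in $\Gamma$ is $G_x$.

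If $n=2$, every $R\in\mathcal S$ is full. The map $R\mapsto\hat R$ is then an equivariant homotopy equivalence from $\mathcal S$ to the discrete set of maximal full algebras. This proves (2).

If $n=3$, an algebra that is not full becomes $\bar k\times\bar k$, with idempotents of ranks one and two. The Galois group cannot exchange them. So these algebras correspond to decompositions $P=L\oplus P'$ with $\operatorname{rk}L=1$, and they are minimal in $\mathcal S$. They form one orbit for each $z=[L]\in J(k)$, with stabilizer $k^\times\times GL(P'_z)$.

Extend $R\mapsto\hat R$ by the identity on these algebras. The resulting map is equivariant and order-preserving, and satisfies $R\subset\hat R$. So $\mathcal S$ is equivariantly homotopy equivalent to its image, which is a bipartite graph.

The edges at $R_x$ correspond to the idempotents of $R_x$ of rank one over $A$. Their $G_x$-orbits correspond to the rational points $z$ in the support of $x$, and the stabilizers are $k^\times\times G_{x-z}$. Divide all stabilizers by the scalars. The long exact sequence for the equivariant homology of a graph is then the sequence in (3). ∎
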